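\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{mathptmx}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\pdeg}{\mathrm{pdeg}}
\newcommand{\OR}{\mathrm{OR}}
\newcommand{\bs}{\mathrm{bs}}
\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}

\title{Tight Bounds on the Probabilistic Degree of OR\\ and of $n$-variate Boolean Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Srinivasan and Venkitesh (2021) asked how small the real probabilistic degree of a Boolean function can be if the function depends on all of its $n$ variables. They placed the answer between $(\log n)^{1/3-o(1)}$ and $O(\sqrt{\log n})$, and showed that the correct exponent is governed by the probabilistic degree of $\OR_n$. The latter was only known to lie between $(\log n)^{1/2-o(1)}$ and $O(\log n)$.

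In this paper, we determine both quantities up to absolute constant factors, for every error $0<\eps\le 1/3$. The least $\eps$-error probabilistic degree of a function that depends on $n$ variables is
\[
\Theta\Big(\min\Big\{\log n,\ \sqrt{\log n\cdot\log(1/\eps)}\Big\}\Big),
\]
and the $\eps$-error probabilistic degree of $\OR_n$ is $\Theta\big(\log\binom{n}{\le \log(1/\eps)}\big)$. For constant error, these are $\Theta(\sqrt{\log n})$ and $\Theta(\log n)$.

Both lower bounds come from a restriction theorem. A function of probabilistic degree $d$ is likely to have \emph{exact} degree at most $d$ on a random subcube through any prescribed point, where each variable is left free with probability $2^{-O(d)}$.
\end{abstract}

\section{Introduction}

\subsection{Background and motivation}

A function $f:\zo^n\to\zo$ is \emph{truly $n$-variate} if, for every $i\in[n]$, there is an input at which flipping the $i$th bit changes $f$. For most standard complexity measures, we know how small the measure can be on such a function.
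\begin{enumerate}
\item The least degree as a real polynomial is $\log n-\Theta(1)$, by work of Nisan and Szegedy~\cite{NS} and of Chiarelli, Hatami and Saks~\cite{CHS}.
\item The least approximate degree is $\Theta(\log n/\log\log n)$, as shown by Ambainis and de Wolf~\cite{AdW}.
\item The least sensitivity is $\Theta(\log n)$, as shown by Simon~\cite{Simon}.
\end{enumerate}
This paper concerns the following measure, which goes back to the circuit lower bounds of Razborov~\cite{Razborov}.

\begin{definition}[Probabilistic degree]
An \emph{$\eps$-error probabilistic polynomial} for $f:\zo^n\to\R$ is a finitely supported random polynomial $\bm P\in\R[x_1,\ldots,x_n]$ with $\Pr[\bm P(a)\ne f(a)]\le\eps$ for all $a\in\zo^n$. We write $\pdeg_\eps(f)$ for the least $d$ such that some such $\bm P$ always has degree at most $d$, and we put $\pdeg(f)=\pdeg_{1/3}(f)$.
\end{definition}

\begin{question}[Srinivasan and Venkitesh~\cite{SV}]
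\label{qn:main}
What is the least value of $\pdeg(f)$ over truly $n$-variate Boolean functions $f$?
\end{question}

The main theorem of~\cite{SV} answers this conditionally: if $\pdeg(\OR_n)=(\log n)^{c\pm o(1)}$, then the least value is $(\log n)^{c/(c+1)\pm o(1)}$. Unconditionally, their arguments give a lower bound of $(\log n)^{1/3-o(1)}$ and an upper bound of $O(\sqrt{\log n})$. Closing the gap therefore requires understanding the OR function.

Beigel, Reingold and Spielman~\cite{BRS} and Tarui~\cite{Tarui} proved that $\pdeg(\OR_n)=O(\log n)$. Meka, Nguyen and Vu~\cite{MNV} gave a superconstant lower bound, and Harsha and Srinivasan~\cite{HS} raised it to $(\log n)^{1/2-o(1)}$. Bhandari, Harsha, Molli and Srinivasan~\cite{BHMS} improved the upper bound for small $\eps$ to $O\big(\log\binom{n}{\le\log(1/\eps)}\big)$. Building on Alon, Bar-Noy, Linial and Peleg~\cite{ABLP}, they nearly matched this bound when $1-\bm P$ is required to be a product of affine forms. They left the case of general polynomials open.

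The general lower bounds for OR use the anti-concentration of a degree-$d$ polynomial with $r$ disjoint monomials of degree $d$. The optimal dependence on $r$ was found recently. Grebennikov~\cite{Greb}, presenting an argument discovered by GPT-6 Pro, bounds the probability of vanishing by $O(2^d\sqrt{d/r})$, and a bound of the same type follows from OpenAI's proof of the asymptotic Gotsman--Linial conjecture~\cite{OpenAI}. However, an exponential dependence on $d$ is unavoidable in such bounds~\cite{MNV,Greb}. The argument of~\cite{HS} thus gives up a factor $2^{\Omega(d)}$ in the number of variables each time it lowers the degree by one, and this stops it at $\sqrt{\log n}$. We know of no earlier lower bound that improves on the exponent $1/2$ for OR, or on the exponent $1/3$ in Question~\ref{qn:main}.

\subsection{Results}

We answer Question~\ref{qn:main} with no hypothesis, up to a constant factor, and for every error. All implied constants in this paper are absolute.

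\begin{theorem}
\label{thm:lbd}
Let $n\ge2$ and $0<\eps\le1/3$. Every truly $n$-variate Boolean function $f$ satisfies
\[
\pdeg_\eps(f)=\Omega\Big(\min\Big\{\log n,\ \sqrt{\log n\cdot\log(1/\eps)}\Big\}\Big).
\]
\end{theorem}

\begin{theorem}
\label{thm:ubd}
Let $n\ge2$ and $0<\eps\le1/3$. Some truly $n$-variate Boolean function $f$ satisfies
\[
\pdeg_\eps(f)=O\Big(\min\Big\{\log n,\ \sqrt{\log n\cdot\log(1/\eps)}\Big\}\Big).
\]
\end{theorem}

For constant $\eps$, the upper bound is due to~\cite{SV}, and Theorem~\ref{thm:ubd} is a routine extension of it. The main new content is in the lower bound. We also show that the upper bound of~\cite{BHMS} for OR is optimal.

\begin{theorem}
\label{thm:or}
For $n\ge1$ and $0<\eps\le1/3$, we have $\pdeg_\eps(\OR_n)=\Theta\big(\log\binom{n}{\le\log(1/\eps)}\big)$.
\end{theorem}

\begin{corollary}
\label{cor:const}
The least probabilistic degree of a truly $n$-variate Boolean function is $\Theta(\sqrt{\log n})$, and $\pdeg(\OR_n)=\Theta(\log n)$.
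\end{corollary}

\begin{remark}
Inserting $\pdeg(\OR_n)=\Theta(\log n)$ into the reduction of~\cite{SV} gives a lower bound of only $\Omega(\sqrt{\log n}/(\log\log n)^2)$. To remove this loss and to handle all $\eps$, we deduce Theorems~\ref{thm:lbd} and~\ref{thm:or} from a common structural statement, given next.
\end{remark}

We identify points of $\zo^n$ with subsets of $[n]$. Let $\mu_p$ be the distribution that includes each element independently with probability $p$. For $a\in\zo^n$ and $X\subseteq[n]$, let $f_{a,X}$ be the function $u\mapsto f(a\oplus u)$ on the subsets $u$ of $X$.

\begin{theorem}[Restriction theorem]
\label{thm:restr}
Let $f:\zo^n\to\R$ satisfy $\pdeg_\eps(f)\le d$, where $\eps\le1/3$. For every $a\in\zo^n$ and every integer $L\ge1$,
\[
\Pr_{\bm X\sim\mu_{4^{-L}}}\big[\deg(f_{a,\bm X})>d\big]\le 3\eps\cdot e^{210d/L}.
\]
\end{theorem}

\subsection{Proof Outline}

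\paragraph{The Restriction Theorem.} Let $Q$ have degree $d$ and be non-zero at the origin. As in~\cite{MNV,HS,BHMS}, we examine $Q$ under the distributions $\mu_{2^{-j}}$, and we call $j$ the \emph{scale}. The Schwartz--Zippel lemma says that $Q$ is non-zero with probability at least $2^{-d}$ at each scale. We prove that the \emph{product} of these probabilities over all scales is still $2^{-O(d)}$ (Lemma~\ref{lem:scales}). Theorem~\ref{thm:restr} follows by applying this to polynomials derived from the difference of two independent copies of $\bm P$.

The first ingredient concerns the uniform distribution. Suppose that a random restriction leaves a $\delta$ fraction of the variables free. We show that the probability that $Q$ survives the restriction exceeds the probability that $Q$ is non-zero by a factor of at most $\exp(4d\delta^{1/3})$ (Lemma~\ref{lem:robust}). This factor is close to $1$ once $\delta$ is polynomially small in $d$, whereas arguments based on disjoint monomials need $\delta$ to be exponentially small.

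To prove this, we attach a unit vector to each point of the cube, and we measure how close a random one of these vectors is to the span of those attached to the support of $Q$. A dimension count bounds the closeness from above. Such counts go back to Smolensky~\cite{Smolensky}. We use a form of an inequality of Nie and Wang~\cite{NW}, and multiplication by $Q$ is played against the filtration by degree as in~\cite{Greb,OpenAI}. A second moment computation, similar to those used for spread measures~\cite{MNSZ}, bounds the closeness from below. The comparison was suggested by results that relate decoding from erasures to decoding from errors~\cite{HSS}.

The second ingredient splits the degree between scales. Choose a random set $X$ at some scale $b$. The scales beyond $b$ are accounted for by the restriction of $Q$ to $X$. The scales well before $b$ are accounted for by the coefficient of a largest monomial of that restriction, viewed as a polynomial in the other variables; this is where the first ingredient is used. The degrees of these two polynomials add up to at most $d$, so we can recurse. The scales just before $b$ have to be skipped, so the recursion controls a Cantor-like set of scales of density at least $1/2$. Averaging over translates of this set, as is done with shifted dyadic grids in harmonic analysis~\cite{NTV}, recovers all the scales.

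\paragraph{The Lower Bounds.} Take $L$ of order $1+d/\log(1/\eps)$. The OR function has full degree on every subcube through the origin, so Theorem~\ref{thm:restr} gives Theorem~\ref{thm:or} quickly. For a general $f$, the same theorem shows that certificates have size $d^{O(1)}2^{O(L)}$ and that each relevant variable has influence at least $2^{-4d\cdot4^L}$.

We then follow the plan of~\cite{SV}: identify variables at random to expose something like an Addressing function, and finish by counting. In~\cite{SV}, the identification has to be injective on certain paths of a decision tree. We use the influence bound instead, which lets us reduce to only $d\cdot2^{O(L)}$ addressing variables. This saving makes the resulting bound $n\le2^{O(dL)}$ tight for small $\eps$ as well.

\paragraph{The Upper Bound.} As in~\cite{AdW,SV}, we use an Addressing function whose address is written in a redundant encoding. A unary encoding is enough for our purposes.

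\section{Preliminaries}

\paragraph{Notation.} We write $\log$ for the logarithm to base $2$, and use boldface for random variables. Functions on the cube are identified with their multilinear polynomials, and $\deg(0)=0$. We abbreviate $Q_{0^n,X}$ to $Q_X$, and put
\[
\alpha_p(Q)=\Pr_{\bm x\sim\mu_p}[Q(\bm x)\ne0].
\]
Intersecting independent samples of $\mu_q$ and $\mu_{p/q}$ gives a sample of $\mu_p$. Hence
\begin{equation}
\label{eq:thin}
\alpha_p(Q)=\E_{\bm X\sim\mu_q}\big[\alpha_{p/q}(Q_{\bm X})\big]\qquad\text{for }0<p\le q\le1.
\end{equation}

\begin{fact}
\label{fac:basic}
The following properties of polynomials are standard.
\begin{enumerate}
\item (Schwartz--Zippel; see~\cite{NS}) If $Q\not\equiv0$ has degree at most $d$, then $\alpha_{1/2}(Q)\ge2^{-d}$.
\item (Substitution) Replacing variables by constants, variables or negated variables does not increase $\pdeg_\eps$.
\item (Error reduction~\cite{HS}) For Boolean $f$, we have $\pdeg_{1/200}(f)=O(\pdeg(f))$.
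\end{enumerate}
\end{fact}

\begin{theorem}[\cite{BHMS}]
\label{thm:BHMS}
For $0<\eps\le1/3$, we have $\pdeg_\eps(\OR_n)=O\big(\log\binom{n}{\le\log(1/\eps)}\big)$.
\end{theorem}

We will often use the bound $\binom{n}{\le k}\le(e\tau)^k$, valid whenever $\tau\ge1$ and $n\le\tau k$.

\paragraph{Some complexity measures.} The \emph{block sensitivity} $\bs(f)$ of a Boolean function $f$ is the largest $b$ for which there are an input $a$ and disjoint sets $B_1,\ldots,B_b$ with $f(a\oplus B_i)\ne f(a)$ for all $i$. A \emph{certificate} for an input $a$ is a set $K\subseteq[n]$ such that $f$ is constant on the inputs that agree with $a$ on $K$.

\begin{theorem}[\cite{NS,Nisan}]
\label{thm:bs}
For Boolean $f$, we have $\bs(f)\le2\deg(f)^2$, and every input has a certificate of size at most $\bs(f)^2$.
\end{theorem}

\paragraph{Correlated points.} Let $\chi_T(x)=(-1)^{|T\cap x|}$. The functions $\chi_T$ with $|T|\le k$ are an orthonormal basis, under the uniform distribution, of the functions of degree at most $k$. For $\rho\in[-1,1]$, a pair $(\bm x,\bm x\oplus\bm u)$ is \emph{$\rho$-correlated} if $\bm x$ is uniform and $\bm u\sim\mu_{(1-\rho)/2}$ is independent of $\bm x$.

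\begin{theorem}[Small-set expansion; see {\cite[Chapter 9]{OD}}]
\label{thm:sse}
If $S\subseteq\zo^n$ has density $\beta$, then both points of a $\rho$-correlated pair lie in $S$ with probability at most $\beta^{2/(1+|\rho|)}$.
\end{theorem}

This is usually stated for $\rho\ge0$. The case $\rho<0$ follows because the probability equals $\sum_T\rho^{|T|}\,\widehat{1_S}(T)^2$.

\section{The Restriction Theorem: Proof of Theorem~\ref{thm:restr}}

We state two lemmas, derive the theorem from them, and then prove them. The first is a Schwartz--Zippel lemma for all scales at once.

\begin{lemma}[Many scales]
\label{lem:scales}
If $Q$ has degree at most $d$ and $Q(0^n)\ne0$, then $\prod_{j\ge1}\alpha_{2^{-j}}(Q)\ge e^{-200d}$.
\end{lemma}

The second needs a definition. Write $Q=\sum_Uc_Ux^U$, where $x^U=\prod_{i\in U}x_i$. Given $X\subseteq[n]$ with $Q_X\not\equiv0$, fix a set $T\subseteq X$ of maximum size with $c_T\ne0$, and define
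\[
Q^X=\sum_{U\subseteq[n]\setminus X}c_{T\cup U}\,x^U.
\]
If $Q_X\equiv0$, we put $Q^X=0$. Since $\deg(Q_X)=|T|$, we have
\begin{equation}
\label{eq:split}
Q^X(0)\ne0\quad\text{and}\quad\deg(Q_X)+\deg(Q^X)\le\deg(Q)\qquad\text{whenever }Q_X\not\equiv0.
\end{equation}

\begin{lemma}[Passing to a coefficient]
\label{lem:coef}
If $Q$ has degree at most $d$ and $0<q\le p\le1/2$, then
\[
\E_{\bm X\sim\mu_q}\big[\alpha_p(Q^{\bm X})\big]\le\exp\big(4d(q/p)^{1/3}\big)\cdot\alpha_p(Q).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:restr}]
By Fact~\ref{fac:basic}, we may assume that $a=0^n$. Let $\bm X\sim\mu_{4^{-L}}$, and consider first a fixed polynomial $Q$ of degree at most $d$. Whenever $Q_X\not\equiv0$, Lemma~\ref{lem:scales} applies to $Q^X$ by~\eqref{eq:split}, and the AM--GM inequality gives
\[
\frac1L\sum_{j=1}^L\alpha_{2^{-j}}(Q^X)\ge e^{-200d/L}.
\]
Take expectations over $\bm X$ and apply Lemma~\ref{lem:coef} with $q=4^{-L}$ and $p=2^{-j}$. Here $q/p\le2^{-L}$, and $4\cdot2^{-L/3}\le10/L$ for all $L\ge1$. We obtain
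\begin{equation}
\label{eq:survive}
\Pr[Q_{\bm X}\not\equiv0]\le e^{210d/L}\cdot\frac1L\sum_{j=1}^L\alpha_{2^{-j}}(Q).
\end{equation}

Now let $\bm P,\bm P'$ be independent copies of an $\eps$-error probabilistic polynomial for $f$ of degree at most $d$, chosen independently of $\bm X$. At each point, $\bm P-\bm P'$ is non-zero with probability at most $2\eps$. Averaging~\eqref{eq:survive} over $Q=\bm P-\bm P'$ yields
\[
\Pr[\bm P_{\bm X}\not\equiv\bm P'_{\bm X}]\le2\eps\cdot e^{210d/L}.
\]
Suppose that $X$ satisfies $\deg(f_X)>d$. Then every outcome of $\bm P'$ differs from $f$ at some point $u\subseteq X$, while $\bm P$ agrees with $f$ at that point with probability at least $2/3$. The left-hand side above is therefore at least $\frac23\Pr[\deg(f_{\bm X})>d]$, and the theorem follows.
\end{proof}

\subsection{The case of many scales}

In this section we prove Lemma~\ref{lem:scales}, assuming Lemma~\ref{lem:coef}. For $Q$ with $Q(0)\ne0$, define
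\[
\lambda_j(Q)=-\ln\alpha_{2^{-j}}(Q)\quad\text{for }j\ge1,\qquad\lambda_j(Q)=0\quad\text{for }j\le0.
\]
Every $Q_X$ is non-zero at the origin. So~\eqref{eq:thin} with $q=2p$, together with the Schwartz--Zippel lemma, shows that
\begin{equation}
\label{eq:onescale}
0\le\lambda_j(Q)\le\deg(Q)\qquad\text{for all }j.
\end{equation}

Define sets of integers $G_m$ and numbers $\ell_m,C_m$ by $G_0=\{0\}$, $\ell_0=C_0=1$ and
\[
G_{m+1}=G_m\cup(G_m+\ell_m+m),\qquad\ell_{m+1}=2\ell_m+m,\qquad C_{m+1}=C_m+20\cdot2^{-m/3}.
\]
By induction, $G_m\subseteq\{0,\ldots,\ell_m-1\}$, $|G_m|=2^m$ and $\ell_m=2^{m+1}-m-1$. Also $C_m\le1+20/(1-2^{-1/3})<100$.

\begin{claim}
\label{clm:cantor}
For all $m\ge0$, all $t\in\mathbb Z$, and all $Q$ in any number of variables with $Q(0)\ne0$,
\[
\sum_{j\in t+G_m}\lambda_j(Q)\le C_m\deg(Q).
\]
\end{claim}

\begin{proof}[Proof of Lemma~\ref{lem:scales}]
Fix $L\ge1$, and sum the inequality of Claim~\ref{clm:cantor} over the integers $t$ with $2-\ell_m\le t\le L$. Each $j\in[L]$ lies in $t+G_m$ for exactly $2^m$ of these $t$, and all the terms are non-negative. Hence
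\[
2^m\sum_{j=1}^L\lambda_j(Q)\le(L+2^{m+1})\cdot100d.
\]
Divide by $2^m$ and let $m\to\infty$ to get $\sum_{j=1}^L\lambda_j(Q)\le200d$. This holds for every $L$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:cantor}]
We use induction on $m$, the base case being~\eqref{eq:onescale}. For the step from $m$ to $m+1$, let $d=\deg(Q)$ and write $t+G_{m+1}=J\cup J'$, where $J=t+G_m$ and $J'=J+\ell_m+m$. Put $b=t+\ell_m+m-1$. Then
\[
j\le b-m\quad\text{for }j\in J,\qquad j\ge b+1\quad\text{for }j\in J'.
\]
If $b\le0$, then $J$ contributes nothing to the sum, and the induction hypothesis applied to $J'$ suffices. So assume $b\ge1$, and let $\bm X\sim\mu_{2^{-b}}$. Both $Q_{\bm X}$ and $Q^{\bm X}$ are always non-zero at the origin.

For $j\in J'$, equation~\eqref{eq:thin} and the convexity of $-\ln$ give
\[
\lambda_j(Q)\le\E\big[\lambda_{j-b}(Q_{\bm X})\big].
\]
For $j\in J$ with $j\ge1$, Lemma~\ref{lem:coef} and the same convexity give
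\[
\lambda_j(Q)\le\E\big[\lambda_j(Q^{\bm X})\big]+4d\cdot2^{-(b-j)/3}.
\]
This last inequality is trivially true for $j\le0$. Its error terms sum over $J$ to at most $4d\sum_{g\ge m}2^{-g/3}\le20d\cdot2^{-m/3}$.

Both $J$ and $J'-b$ are translates of $G_m$. Thus the induction hypothesis and~\eqref{eq:split} imply
\[
\sum_{j\in J\cup J'}\lambda_j(Q)\le C_m\E\big[\deg(Q_{\bm X})+\deg(Q^{\bm X})\big]+20d\cdot2^{-m/3}\le C_{m+1}d.\qedhere
\]
\end{proof}

\subsection{The case of a single scale}

We deduce Lemma~\ref{lem:coef} from the following statement about the uniform distribution.

\begin{lemma}[Robust Schwartz--Zippel]
\label{lem:robust}
Let $Q$ have degree at most $d$, and let $0<\delta\le1$. If $\bm a\in\zo^n$ is uniform and $\bm X\sim\mu_\delta$ is independent of $\bm a$, then
\[
\Pr[Q_{\bm a,\bm X}\not\equiv0]\le\exp\big(4d\delta^{1/3}\big)\cdot\alpha_{1/2}(Q).
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:coef}]
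For an assignment $y$ to the variables outside $X$, the number $Q^X(y)$ is a coefficient of the polynomial obtained by substituting $y$ into $Q$. Hence $\E[\alpha_p(Q^{\bm X})]\le\Pr[Q|_{\bm\tau}\not\equiv0]$, where $\bm\tau$ is the random restriction that independently makes each variable free, $1$ or $0$ with probabilities
\[
q,\qquad p(1-q),\qquad(1-p)(1-q).
\]
Let $\bm\tau'$ be defined in the same way with the probabilities $2q$, $p-q$ and $1-p-q$. We have $p-q\le p(1-q)$ and $1-p-q\le(1-p)(1-q)$. So we can couple the two restrictions in such a way that $\bm\tau'$ is obtained from $\bm\tau$ by freeing some more variables. It follows that $\Pr[Q|_{\bm\tau}\not\equiv0]\le\Pr[Q|_{\bm\tau'}\not\equiv0]$.

Here is another way to sample $\bm\tau'$. Choose $\bm Y\sim\mu_{2p}$ and set the variables outside $\bm Y$ to $0$. Then leave each variable of $\bm Y$ free with probability $q/p$, and otherwise give it a uniformly random value. Applying Lemma~\ref{lem:robust} to $Q_{\bm Y}$ with $\delta=q/p$, and then~\eqref{eq:thin}, we get
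\[
\Pr[Q|_{\bm\tau'}\not\equiv0]\le\exp\big(4d(q/p)^{1/3}\big)\E\big[\alpha_{1/2}(Q_{\bm Y})\big]=\exp\big(4d(q/p)^{1/3}\big)\,\alpha_p(Q).\qedhere
\]
\end{proof}

We turn to Lemma~\ref{lem:robust}. We may assume that $Q\not\equiv0$. If $\delta\ge1/8$, then the right-hand side is at least $e^{2d}2^{-d}\ge1$, so we may also assume that $\delta<1/8$. Let $S$ be the set of points where $Q$ is non-zero, let $\alpha=|S|/2^n$, and put
\[
\rho=\delta^{1/3}<\frac12,\qquad z=\frac{1-\rho}{1+\rho},\qquad w(T)=\frac{z^{|T|}}{(1+z)^n}\quad\text{for }T\subseteq[n].
\]
For $x\in\zo^n$, let $\varphi_x$ be the real vector, indexed by the subsets of $[n]$, with entries $\varphi_x(T)=\sqrt{w(T)}\,\chi_T(x)$. Under the standard inner product,
\begin{equation}
\label{eq:gram}
\langle\varphi_x,\varphi_y\rangle=\prod_{i=1}^n\frac{1+(-1)^{x_i+y_i}z}{1+z}=\rho^{|x\oplus y|}.
\end{equation}
Let $W$ be the span of $\{\varphi_y:y\in S\}$, and let $\Pi$ be the matrix of the orthogonal projection onto $W$.

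\begin{claim}
\label{clm:upper}
For uniform $\bm a$, we have $\E\big[\|\Pi\varphi_{\bm a}\|^2\big]\le z^{-d}\alpha$.
\end{claim}

\begin{claim}
\label{clm:lower}
For every $a\in\zo^n$, we have $\Pr_{\bm X\sim\mu_\delta}[Q_{a,\bm X}\not\equiv0]\le(1+\rho)^d\,\|\Pi\varphi_a\|^2$.
\end{claim}

Together, the claims bound the probability in Lemma~\ref{lem:robust} by $\big((1+\rho)^2/(1-\rho)\big)^d\alpha$. Since $\rho<1/2$, this is at most $e^{4d\rho}\alpha$, as required. It remains to prove the two claims.

\begin{proof}[Proof of Claim~\ref{clm:upper}]
By the orthonormality of the $\chi_T$, the matrix $\E[\varphi_{\bm a}\varphi_{\bm a}^{\top}]$ is diagonal with entries $w(T)$. Therefore
\begin{equation}
\label{eq:trace}
\E\big[\|\Pi\varphi_{\bm a}\|^2\big]=\sum_Tw(T)\,\Pi_{T,T}.
\end{equation}
For $k\ge0$, let $V_k$ be the space of functions on $\zo^n$ of degree at most $k$, and let $N_k=\binom{n}{\le k}$ be its dimension. Let $h_k$ be the rank of the matrix $(\chi_T(y))_{|T|\le k,\,y\in S}$, which is the dimension of the restriction of $V_k$ to $S$. We show that
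\begin{equation}
\label{eq:hilbert}
\sum_{|T|\le k}\Pi_{T,T}\ \le\ h_k\ \le\ \alpha N_{k+d}.
\end{equation}

For the first inequality, consider the principal submatrix of $\Pi$ indexed by the sets of size at most $k$. Its eigenvalues lie in $[0,1]$, so its trace is at most its rank. Its columns are vectors of $W$ truncated to these coordinates, and such truncations form a space of dimension $h_k$. So the rank is at most $h_k$.

For the second inequality, note that $Qg\equiv0$ exactly when $g$ vanishes on $S$. Hence $\{Qg:g\in V_k\}$ is a subspace of $V_{k+d}$ of dimension $h_k$, and all its members vanish outside $S$. Take a basis $u_1,\ldots,u_{h_k}$ of this subspace that is orthonormal under the uniform distribution, and extend it to an orthonormal basis of $V_{k+d}$. At any point $x$, the sum of the squares of the members of an orthonormal basis of $V_{k+d}$ does not depend on the basis, so it equals $\sum_{|T|\le k+d}\chi_T(x)^2=N_{k+d}$. Thus $\sum_iu_i(x)^2$ is at most $N_{k+d}$ on $S$ and is zero elsewhere. Averaging over $x$ gives $h_k\le\alpha N_{k+d}$.

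Finally, we use the identity $z^{|T|}=(1-z)\sum_{k\ge|T|}z^k$ and~\eqref{eq:hilbert} to get
\begin{align*}
\sum_Tz^{|T|}\,\Pi_{T,T}&=(1-z)\sum_{k\ge0}z^k\sum_{|T|\le k}\Pi_{T,T}\le\alpha(1-z)\sum_{k\ge0}z^kN_{k+d}\\
&\le\alpha z^{-d}(1-z)\sum_{k\ge0}z^kN_k=\alpha z^{-d}(1+z)^n.
\end{align*}
Dividing by $(1+z)^n$ and comparing with~\eqref{eq:trace} proves the claim.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:lower}]
Let $\mathcal E$ be the event that $Q_{a,\bm X}\not\equiv0$, and let $\pi$ be its probability. We may assume that $\pi>0$. When $\mathcal E$ occurs, let $\bm T$ be an inclusion-minimal subset of $\bm X$ with $a\oplus\bm T\in S$, chosen by some fixed rule. By minimality, $Q_{a,\bm T}$ is a non-zero multiple of the product of all its variables, so $|\bm T|\le d$. When $\mathcal E$ fails, put $\bm T=\emptyset$. Define
\[
v=\E\big[1_{\mathcal E}\,\rho^{-|\bm T|}\,\varphi_{a\oplus\bm T}\big]\in W.
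\]
By~\eqref{eq:gram}, we have $\langle v,\varphi_a\rangle=\pi$.

To bound the norm of $v$, let $(\bm X',\bm T',\mathcal E')$ be an independent copy of $(\bm X,\bm T,\mathcal E)$. Using~\eqref{eq:gram} again, and then $\bm T'\subseteq\bm X'$, we get
\[
\|v\|^2=\E\big[1_{\mathcal E}1_{\mathcal E'}\,\rho^{-2|\bm T\cap\bm T'|}\big]\le\E\big[1_{\mathcal E}\,\rho^{-2|\bm T\cap\bm X'|}\big]=\E\big[1_{\mathcal E}\,(1-\delta+\delta\rho^{-2})^{|\bm T|}\big]\le\pi(1+\rho)^d.
\]
Since $v\in W$, the Cauchy--Schwarz inequality gives
\[
\pi^2=\langle v,\Pi\varphi_a\rangle^2\le\pi(1+\rho)^d\,\|\Pi\varphi_a\|^2.\qedhere
\]
\end{proof}

\section{The Lower Bounds: Proofs of Theorems~\ref{thm:lbd} and~\ref{thm:or}}

Both lower bounds can only get stronger as $\eps$ decreases. So by error reduction (Fact~\ref{fac:basic}), it is enough to prove them for $\eps\le1/200$. Throughout this section, $f$ is a non-constant Boolean function on $n$ variables, and
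\[
0<\eps\le\frac1{200},\qquad d=\pdeg_\eps(f),\qquad L=\left\lceil\frac{420d}{\ln(1/\eps)}\right\rceil,\qquad\delta=4^{-L}.
\]
Note that $d\ge1$, as $f$ is not constant. We have $e^{210d/L}\le\eps^{-1/2}$ and $6\sqrt\eps<1/2$. Thus Theorem~\ref{thm:restr} shows that for every real-valued function $g$ with $\pdeg_{2\eps}(g)\le d$ and every point $a$,
\begin{equation}
\label{eq:half}
\Pr_{\bm X\sim\mu_\delta}\big[\deg(g_{a,\bm X})\le d\big]>\frac12.
\end{equation}
We also need a simple observation about a random set $\bm X\sim\mu_\delta$ in a universe of size $b$. For $K\ge1$,
\begin{equation}
\label{eq:cheb}
\Pr[|\bm X|\le K]>\frac12\quad\Longrightarrow\quad b\le8K\cdot4^L.
\end{equation}
Indeed, if $b\delta>8K$, then Chebyshev's inequality bounds the probability by $4/(b\delta)<1/2$.

\subsection{The case of the OR function}

\begin{proof}[Proof of Theorem~\ref{thm:or}]
The upper bound is Theorem~\ref{thm:BHMS}. For the lower bound, let $f=\OR_n$ and $k=\log(1/\eps)$. If $d\ge n$, there is nothing to prove, since $\log\binom{n}{\le k}\le n$. So assume that $d<n$.

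A polynomial of degree at most $d$ disagrees with $\OR_{d+1}$ on at least one of its $2^{d+1}$ inputs. Hence $\eps\ge2^{-(d+1)}$, which means that $k\le d+1\le\min\{n,2d\}$. In particular, $L=O(d/k)$.

For every $X$ we have $\deg(f_X)=|X|$. So~\eqref{eq:half} and~\eqref{eq:cheb} give $n\le8d\cdot4^L$, and therefore $n/k\le2^{O(d/k)}$. We conclude that
\[
\log\binom{n}{\le k}\le k\log(en/k)=O(d).\qedhere
\]
\end{proof}

\subsection{Certificates and influences}

We return to a general $f$. For $i\in[n]$, let $S_i=\{x:f(x)\ne f(x\oplus\{i\})\}$. The density of $S_i$ is the \emph{influence} of the $i$th variable.

\begin{lemma}
\label{lem:cert}
We have $\bs(f)\le16d^2\cdot4^L$. Consequently, every input has a certificate of size at most $c:=256\,d^4\cdot16^L$.
\end{lemma}

\begin{proof}
Let $a$ and $B_1,\ldots,B_b$ witness $b=\bs(f)$. For $u\subseteq[b]$, define $g(u)=f\big(a\oplus\bigcup_{i\in u}B_i\big)$. Then $\pdeg_\eps(g)\le d$ by Fact~\ref{fac:basic}. For each $X\subseteq[b]$, the Boolean function $g_X$ is sensitive to all its variables at the origin. By Theorem~\ref{thm:bs}, $\deg(g_X)\le d$ therefore implies $|X|\le2d^2$. Now~\eqref{eq:half} and~\eqref{eq:cheb} give the bound on $b$, and Theorem~\ref{thm:bs} gives the bound on certificates.
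\end{proof}

\begin{lemma}
\label{lem:inf}
If $S_i\ne\emptyset$, then $S_i$ has density at least $2^{-\ell}$, where $\ell:=4d\cdot4^L$.
\end{lemma}

\begin{proof}
The set $S_i$ is the support of $g(x)=f(x)-f(x\oplus\{i\})$. If $\bm P$ is an $\eps$-error probabilistic polynomial for $f$, then $\bm P(x)-\bm P(x\oplus\{i\})$ is a $2\eps$-error probabilistic polynomial for $g$. So~\eqref{eq:half} applies to $g$.

Fix $a\in S_i$. Choose $\bm X\sim\mu_\delta$ and then a uniformly random subset $\bm u\subseteq\bm X$, so that $\bm u\sim\mu_{\delta/2}$. The function $g_{a,\bm X}$ is never identically zero, and it has degree at most $d$ with probability more than $1/2$. By the Schwartz--Zippel lemma,
\[
\Pr[a\oplus\bm u\in S_i]\ge2^{-d-1}.
\]
Let $\beta$ be the density of $S_i$. Summing over $a\in S_i$ and applying Theorem~\ref{thm:sse} with $\rho=1-\delta$, we get $2^{-d-1}\beta\le\beta^{2/(2-\delta)}\le\beta^{1+\delta/2}$. Hence $\beta\ge2^{-2(d+1)/\delta}\ge2^{-\ell}$.
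\end{proof}

\subsection{Finding an Addressing function}

Given $b\in\zo^n$ and $h:[n]\to[m]$, define a map $\xi_{b,h}:\zo^m\to\zo^n$ by $\xi_{b,h}(y)_j=b_j\oplus y_{h(j)}$. We need two lemmas, which are proved by standard methods in Appendix~\ref{sec:app}. The first is a version, for very small sets, of the sampling lemma of Amireddy, Behera, Paraashar, Srinivasan and Sudan~\cite[Lemma 2.4]{ABPSS}. The second is a variant of the random function lower bound of~\cite{SV}.

\begin{lemma}
\label{lem:hit}
Let $S\subseteq\zo^n$ have density at least $2^{-\ell}$. For independent and uniformly random $\bm b$ and $\bm h$, the image of $\xi_{\bm b,\bm h}$ meets $S$ with probability at least $\frac12e^{-\ell^2/m}$.
\end{lemma}

\begin{lemma}
\label{lem:count}
Let $y^1,\ldots,y^t\in\zo^m$. Suppose that every vector in $\zo^t$ has the form $(F(y^1),\ldots,F(y^t))$ for some $F$ with $\pdeg_{1/200}(F)\le d$. Then $t\le2\binom{m}{\le d}$.
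\end{lemma}

With these in hand, we can bound the number of variables of $f$.

\begin{lemma}
\label{lem:junta}
If $f$ is truly $n$-variate, then $n\le2^{O(dL)}$.
\end{lemma}

\begin{proof}
Let $c$ and $\ell$ be as in Lemmas~\ref{lem:cert} and~\ref{lem:inf}, and put $m=\ell^2/d=16d\cdot16^L$. All the sets $S_i$ are non-empty. By Lemmas~\ref{lem:inf} and~\ref{lem:hit} and averaging, there is a map $\xi=\xi_{b,h}$ whose image meets $S_i$ for every $i$ in some set $I\subseteq[n]$ with $|I|\ge ne^{-d}/2$.

For each $i\in I$, fix $y^i\in\zo^m$ with $\xi(y^i)\in S_i$. Take certificates of size at most $c$ for the two inputs $\xi(y^i)$ and $\xi(y^i)\oplus\{i\}$, and let $K_i$ be their union with $i$ removed. The function $f$ takes different values at these two inputs. So there is a bit $\sigma_i$ such that
\begin{equation}
\label{eq:address}
f(x)=x_i\oplus\sigma_i\qquad\text{for every $x$ that agrees with $\xi(y^i)$ on $K_i$.}
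\end{equation}

Next we choose the addressed variables. Given $A\subseteq[n]$, call $i\in I$ \emph{good} if $i\in A$ and $A\cap K_i=\emptyset$. Since $|K_i|\le2c$, each $i\in I$ is good for $\bm A\sim\mu_{1/(4c)}$ with probability at least $\frac1{4c}\cdot\frac12$. Fix a set $A$ for which the number $t$ of good indices is at least $|I|/(8c)$.

For $z\in\zo^A$ and $y\in\zo^m$, let $F_z(y)$ be the value of $f$ at the input that equals $z$ on $A$ and equals $\xi(y)$ outside $A$. By Fact~\ref{fac:basic}, we have $\pdeg_\eps(F_z)\le d$ for every $z$. By~\eqref{eq:address}, we have $F_z(y^i)=z_i\oplus\sigma_i$ for every good $i$. As $z$ varies, these $t$ values run over all of $\zo^t$. Lemma~\ref{lem:count} now gives $t\le2\binom{m}{\le d}$, and so
\[
n\le16c\,e^d\,t\le32c\,e^d\,\big(16e\cdot16^L\big)^d=2^{O(dL)}.\qedhere
\]
\end{proof}

\subsection{Finishing the proof of Theorem~\ref{thm:lbd}}

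By Lemma~\ref{lem:junta} and the choice of $L$, a truly $n$-variate $f$ satisfies
\[
\log n=O(dL)=O\left(d+\frac{d^2}{\log(1/\eps)}\right).
\]
One of the two terms on the right must be $\Omega(\log n)$. Hence $d=\Omega(\log n)$ or $d=\Omega\big(\sqrt{\log n\cdot\log(1/\eps)}\big)$, which proves the theorem.

\section{The Upper Bound: Proof of Theorem~\ref{thm:ubd}}

The function below is that of~\cite{SV}, which in turn follows~\cite{AdW}, except that the address is encoded in unary and invalid addresses are rejected. We may assume that $n$ exceeds a large absolute constant, because $\deg(f)\le n$ for all $f$.

\paragraph{Construction.} Let $r\ge1$ and $s\ge2$ be integers with $rs<n\le s^r$, and fix a set $\Gamma\subseteq[s]^r$ of size $n-rs$. The variables are $x_{j,i}$ for $j\in[r]$ and $i\in[s]$, together with $y_\gamma$ for $\gamma\in\Gamma$. We say that $x$ \emph{encodes} $\gamma\in[s]^r$ if, for each $j$, the block $(x_{j,1},\ldots,x_{j,s})$ has a single $1$, in position $\gamma_j$. Define
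\[
f(x,y)=\begin{cases}y_\gamma&\text{if $x$ encodes some $\gamma\in\Gamma$,}\\0&\text{otherwise.}\end{cases}
\]

\paragraph{Analysis.} Take an input where $x$ encodes $\gamma\in\Gamma$ and $y_\gamma=1$. Flipping $y_\gamma$, or any one bit of $x$, changes $f$ from $1$ to $0$. So $f$ is truly $n$-variate. Moreover, with $N=r\binom s2$,
\[
f(x,y)=\Big(1-\OR_N\big(x_{j,i}\,x_{j,i'}:j\in[r],\ i<i'\big)\Big)\cdot\sum_{\gamma\in\Gamma}y_\gamma\prod_{j=1}^rx_{j,\gamma_j}.
\]
To see this, note that the first factor vanishes if some block has two $1$s, and that otherwise the sum equals $f(x,y)$. Replacing $\OR_N$ by a probabilistic polynomial gives
\[
\pdeg_\eps(f)\le2\,\pdeg_\eps(\OR_N)+r+1.
\]

\paragraph{Parameters.} Let $k=\log(1/\eps)>1$. If $k\ge\log n$, take $s=2$ and $r=\lceil\log n\rceil$. Then $N=r$, and $\pdeg_\eps(f)\le3r+1=O(\log n)$.

If $k<\log n$, take
\[
u=\Big\lceil\sqrt{(\log n)/k}\,\Big\rceil,\qquad s=2^u,\qquad r=\lceil(\log n)/u\rceil.
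\]
Then $s^r\ge n$, and $rs\le(\log n+1)2^{\sqrt{\log n}+1}<n$. We also have $r\le ku+1\le ks$, so $N\le ks^3$. By Theorem~\ref{thm:BHMS}, $\pdeg_\eps(\OR_N)=O(k\log(es^3))=O(ku)$. Thus $\pdeg_\eps(f)=O(ku)=O(\sqrt{k\log n})$, and the theorem is proved.

\appendix

\section{Proofs of the sampling and counting lemmas (Lemmas~\ref{lem:hit} and~\ref{lem:count})}
\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lem:hit}]
Let $\beta\ge2^{-\ell}$ be the density of $S$, and let $\bm Z$ be the fraction of $y\in\zo^m$ with $\xi_{\bm b,\bm h}(y)\in S$. Each point $\xi_{\bm b,\bm h}(y)$ is uniform, so $\E[\bm Z]=\beta$.

For fixed $y$ and $y'$, the pair $(\xi_{\bm b,\bm h}(y),\xi_{\bm b,\bm h}(y'))$ is $\rho$-correlated with $\rho=1-2|y\oplus y'|/m$. By Theorem~\ref{thm:sse}, both points lie in $S$ with probability at most
\[
\beta^{2/(1+|\rho|)}\le\beta^{2-2|\rho|}\le\beta^2e^{\theta|\rho|},\qquad\text{where }\theta=2\ell\ln2.
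\]
When $y$ and $y'$ are uniform and independent, the correlation $\bm\rho$ is the average of $m$ independent uniform signs. Hence
\[
\E\big[e^{\theta|\bm\rho|}\big]\le2\cosh(\theta/m)^m\le2e^{\theta^2/(2m)}\le2e^{\ell^2/m}.
\]
It follows that $\E[\bm Z^2]\le2\beta^2e^{\ell^2/m}$, and so $\Pr[\bm Z>0]\ge\E[\bm Z]^2/\E[\bm Z^2]\ge\frac12e^{-\ell^2/m}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
Let $N=\binom{m}{\le d}$. The vectors $(R(y^1),\ldots,R(y^t))$, where $R$ has degree at most $d$, form a subspace $V\subseteq\R^t$ of dimension at most $N$. By the hypothesis and averaging, every $v\in\zo^t$ agrees with some member of $V$ outside a set $E\subseteq[t]$ of size at most $t/200$.

We count the vectors $v$ by specifying $E$, the values of $v$ on $E$, and the values of $v$ outside $E$. There are at most $2^{H(1/200)t}$ choices for $E$, where $H$ is the binary entropy function, and at most $2^{t/200}$ choices for the values on $E$. The values outside $E$ form a Boolean vector in the projection of $V$ to $[t]\setminus E$. In a subspace of dimension at most $N$, some set of at most $N$ coordinates determines all the others, so the subspace contains at most $2^N$ Boolean vectors (an observation of Odlyzko~\cite{Odl}). Altogether,
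\[
2^t\le2^{(H(1/200)+1/200)t+N}\le2^{t/2+N},
\]
which gives $t\le2N$.
\end{proof}

\end{document}
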